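# R-matrices separate virtual links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two inequivalent virtual links are distinguished by the partition function of a finite-dimensional complex R-matrix. This answers a question of Schrijver. We also prove that the numbers of colourings by finite biquandles determine an oriented virtual link up to reversed mirror images of its split parts. This implies the conjectured completeness of the fundamental biquandle, and the same proof gives the conjectured completeness of finite quandle colourings for classical links. The proofs use Xu's profinite rigidity theorem for Kleinian lattices.

## 1. Introduction

A *virtual link diagram* is a 4-regular graph with a cyclic order of the edges at each vertex, and with one opposite pair marked as overcrossing. Vertexless loops are allowed. A *virtual link* is a class of diagrams under Reidemeister moves.

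An *R-matrix* is a tensor $R\in(\mathbb C^n)^{\otimes4}$ with $R_{ijkl}=R_{klij}$ that satisfies the tensor forms of the three moves:

$$\sum_aR_{iaaj}=\delta_{ij},\qquad \sum_{a,b}R_{ijab}R_{alkb}=\delta_{ik}\delta_{jl},$$

$$\sum_{a,b,c}R_{iabh}R_{jkca}R_{bclm}=\sum_{a,b,c}R_{ijbc}R_{bkla}R_{camh}.$$

Its *partition function* $f_R$ is obtained by placing $R$ at every crossing and contracting along the edges. Schrijver [Sc] and Regts, Schrijver and Sevenster [RSS] characterized the invariants of this form. The paper [Sc] ends with the open problem of whether partition functions separate virtual links.

**Theorem A.** *If $L$ and $L'$ are different unoriented virtual links, then $f_R(L)\ne f_R(L')$ for some R-matrix $R$.*

The *reversed mirror image* of an oriented diagram is obtained by reversing all cyclic orders and all strand orientations, keeping the overcrossings. Biquandles are recalled in §3, and split parts are defined in §2.

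**Theorem B.** *For oriented virtual links $L,L'$, the following are equivalent.*

1. *$L$ and $L'$ have the same number of colourings by every finite biquandle.*
2. *Their fundamental biquandles are isomorphic.*
3. *$L'$ is obtained from $L$ by replacing some split parts by their reversed mirror images.*

*If $L$ and $L'$ are classical, finite quandles suffice in (1).*

**Corollary C.** *A linear combination of diagrams is annihilated by all R-matrix partition functions if and only if it is zero modulo Reidemeister moves.*

Indeed, R-matrices form a monoid under tensor product. By Theorem A, different links define different characters $R\mapsto f_R(L)$ of this monoid, and different characters are linearly independent.

As in [Sc], our R-matrices are complex. We do not decide whether the real ones of [RSS] suffice.

### Previous results

For classical knots, completeness of the fundamental quandle up to reversed mirror image is due to Joyce and Matveev. The equivalence (2)⇔(3) for virtual knots is a long-standing conjecture; see [FJK], [FKM] and [NOSY].

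The last sentence of Theorem B was conjectured for knots in [CESY] and for links by Darné [Da], who reformulated it as a profinite rigidity problem. Xu [X1] showed that profinite completions determine link exteriors up to finitely many possibilities. The preprint [M] concerns the recognition of classical knots from finite quotients, and we claim no priority for classical knots.

The strongest earlier result, which we use, is the following. It is from a 2026 preprint; a second proof is given in [C].

**Xu's theorem** [X2]. *If $\Gamma',\Gamma$ are lattices in $\mathrm{PSL}_2(\mathbb C)$, every isomorphism $\widehat{\Gamma'}\to\widehat\Gamma$ of profinite completions is, up to an inner automorphism, induced by an isomorphism $\Gamma'\to\Gamma$.*

Sections 2–6 do not use this theorem. They already show that finite biquandles detect the virtual unknot and the virtual genus. Section 9 gives a separate proof of (2)⇒(3) for non-split links, including all virtual knots, using only classical 3-manifold topology.

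### Method

A virtual link lives in a thickened surface, but an R-matrix does not see the surface. Hence most finite quotients of the group of the link exterior give no virtual link invariant.

We use groups with an exact factorization $G=G_+G_-$, and send the top of the thickened surface into $G_+$ and the bottom into $G_-$ (§3). The main new point is that, when the surface cannot be destabilized, there are enough such groups to recover the whole profinite completion with its peripheral structure (§§4–6). We then turn a profinite isomorphism into a homeomorphism (§§7–8).

Standard facts on 3-manifolds are used as presented in [AFW]. A bar over a subgroup denotes its closure in the profinite completion.

## 2. Topological preliminaries

### Reduced representatives

A virtual link is represented by a link $L\subset\Sigma\times I$, where $\Sigma$ is a closed oriented surface, possibly disconnected. The virtual link is unchanged by isotopy, by orientation-preserving homeomorphisms of $\Sigma$, by surgery along curves missing the diagram, and by deleting empty components of $\Sigma$. The sublinks over the components of $\Sigma$ are the *parts*.

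For a part, with $\Sigma$ now connected, we use the following notation.

* $M$ is its exterior in $\Sigma\times I$, or in $S^3$ if $\Sigma$ is a sphere.
* $\pi=\pi_1M$, based at a vertical arc missing $L$.
* $A,B\le\pi$ are the groups of the *top* $\Sigma\times1$ and the *bottom* $\Sigma\times0$. They are trivial in genus zero. Each is a retract of $\pi$, so $\bar A=\hat A$ and $\bar B=\hat B$.
* $T_i$ is the boundary torus of the $i$-th component, with meridian $m_i$ and longitude $l_i$.

The group $H_1(M)/H_1(B)$ is free on the meridians. Let $w_i:\pi\to\mathbb Z$ be the coefficient of $m_i$. We normalize $l_i$ by $w_i(l_i)=0$.

A representative is *reduced* if, for each part, $M$ is irreducible and

$$A\cap gBg^{-1}=1\quad\text{for all }g\in\pi.\tag{2.1}$$

**Lemma 2.1** (cf. [Ku]). *Every virtual link has a reduced representative.*

*Proof.* Among representatives without empty components, minimize the total genus minus the number of components of $\Sigma$. An essential sphere in $M$ would allow us to move a sublink to a new sphere component, lowering this quantity.

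If (2.1) fails, the annulus theorem gives an embedded essential annulus from top to bottom. It is isotopic in $\Sigma\times I$ to a vertical annulus $\gamma\times I$. Surgery on $\gamma$ again lowers the quantity. ∎

We always use reduced representatives. Their parts are the *split parts* of Theorem B. For a classical link we put each non-split factor on its own sphere.

### The double

In positive genus, let $N=M\cup M^\sharp\subset\Sigma\times S^1$ be the double of $M$ along top and bottom. Then

$$\pi_1N=\langle\pi,\pi^\sharp,t\mid a^\sharp=a\ (a\in A),\ \ tb^\sharp t^{-1}=b\ (b\in B)\rangle.\tag{2.2}$$

Let $\varepsilon:\pi_1N\to\mathbb Z$ kill $\pi$ and $\pi^\sharp$ and send $t$ to $1$. The next lemma holds for any 3-manifold with two distinguished incompressible boundary components of positive genus.

**Lemma 2.2.** *Condition (2.1) holds if and only if $\varepsilon$ vanishes on every subgroup of $\pi_1N$ isomorphic to $\mathbb Z^2$.*

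*Proof.* If $1\ne a=gbg^{-1}$, then $a$ and $gt(g^\sharp)^{-1}$ generate a $\mathbb Z^2$ on which $\varepsilon\neq0$.

Conversely, such a $\mathbb Z^2$ translates an axis in the Bass–Serre tree of (2.2), and some nontrivial element of it fixes the axis pointwise. Since $\varepsilon\ne0$, the axis contains a top edge adjacent to a bottom edge. This contradicts (2.1). ∎

### Toral manifolds

Call a compact connected 3-manifold *toral* if it is irreducible, has nonempty incompressible boundary consisting of tori, is not $T^2\times I$, and embeds in $S^3$ or in $\Sigma\times S^1$ with $\Sigma$ of positive genus. The double $N$ is toral.

These ambient manifolds contain no Klein bottle. An embedded Klein bottle would be one-sided, and so would have a nonzero mod 2 homology class. This is impossible in $S^3$. In $\pi_1\Sigma\times\mathbb Z$ no nontrivial element is conjugate to its inverse, so every map from a Klein bottle to $\Sigma\times S^1$ factors up to homotopy through a circle.

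Hence each JSJ piece $P$ of a toral manifold is either hyperbolic, or Seifert fibred over an orientable orbifold of negative Euler characteristic. We write $h_P$ for the fibre. The fibres on the two sides of a JSJ torus have different slopes.

**Lemma 2.3.** *For a toral manifold $W$ there is $n\ge1$ with the following property. Choose a finite-index subgroup $\Lambda_T\le n\pi_1T$ for every JSJ or boundary torus $T$. Suppose that, for each Seifert piece $P$, the group $\Lambda_T\cap\langle h_P\rangle=\langle h_P^{a_P}\rangle$ is the same for all $T\subset\partial P$. Then some homomorphism from $\pi_1W$ to a finite group has kernel $\Lambda_T$ on each $\pi_1T$.*

*Proof.* For a single hyperbolic piece, this is the cusp covering property of [BN, Conjecture 5.1]. It follows from the relatively hyperbolic form of Wise's malnormal special quotient theorem [Ws, Ei]; see also [Sh].

For a Seifert piece, write $\Lambda_T=\langle h_P^{a_P},s_T\rangle$. For $n$ large, killing all $s_T$ gives a central extension of a cocompact Fuchsian group by $\langle h_P\rangle\cong\mathbb Z$. Killing $h_P^{a_P}$ as well gives a residually finite group in which each $\pi_1T/\Lambda_T$ embeds.

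The resulting finite quotients of the pieces form a graph of finite groups. Its fundamental group is virtually free, so it has a finite quotient that is injective on the vertex groups. ∎

Any multiples $a_P$ of $n$ can be prescribed: on a torus between Seifert pieces $P$ and $P_1$, take $\langle h_P^{a_P},h_{P_1}^{a_{P_1}}\rangle$. This has three consequences.

* **(L1)** On one boundary torus, any finite-index kernel in $n\pi_1T$ can be prescribed.
* **(L2)** Such kernels can be prescribed independently on two boundary tori that do not lie on the same Seifert piece.
* **(L3)** The closure of a boundary torus group is not conjugate into the closure of a JSJ torus group, since its image in a finite quotient can be made larger.

## 3. R-matrices from factorized groups

A *factorized group* is a group $G$ with subgroups $G_\pm$ such that every $g\in G$ is uniquely $g_+g_-^{-1}$ with $g_\pm\in G_\pm$. That such groups give solutions of the Yang–Baxter equation goes back to Weinstein–Xu and Lu–Yan–Zhu [LYZ].

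A *crossed set* is a $G$-set $X$ with a map $\mu:X\to G$ such that $\mu(gx)=g\mu(x)g^{-1}$ and $\mu(x)x=x$. Write $x_\pm=\mu(x)_\pm$ and put

$$x\mathbin{\overline\triangleright}y=y_+^{-1}x,\qquad x\mathbin{\underline\triangleright}y=y_-^{-1}x.$$

Recall that two operations make $X$ a *biquandle* if the following hold.

(i) $x\mathbin{\overline\triangleright}x=x\mathbin{\underline\triangleright}x$.

(ii) Both operations are bijective in the first variable, and $(x,y)\mapsto(x^*,y^*):=(x\mathbin{\overline\triangleright}y,\ y\mathbin{\underline\triangleright}x)$ is bijective.

(iii) For all $x,y,z$,

$$(z\mathbin{\overline\triangleright}x)\mathbin{\overline\triangleright}y^*=(z\mathbin{\overline\triangleright}y)\mathbin{\overline\triangleright}x^*,\quad
(z\mathbin{\underline\triangleright}x)\mathbin{\overline\triangleright}y^*=(z\mathbin{\overline\triangleright}y)\mathbin{\underline\triangleright}x^*,\quad
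(z\mathbin{\underline\triangleright}x)\mathbin{\underline\triangleright}y^*=(z\mathbin{\underline\triangleright}y)\mathbin{\underline\triangleright}x^*.$$

It is a *quandle* if $x\mathbin{\overline\triangleright}y=x$ always.

A *colouring* of an oriented diagram labels the edges by $X$ according to the following rule. Draw a crossing with both strands pointing north. If the over- and under-edge adjoining the western region have colours $x$ and $y$, then the other over- and under-edge have colours $x^*$ and $y^*$.

The axioms ensure that, for given boundary colours, the colourings of the two sides of any oriented Reidemeister move correspond bijectively. The *fundamental biquandle* is generated by the edges subject to the crossing relations, so its homomorphisms to $X$ are the colourings.

**Lemma 3.1.** *Every crossed set is a biquandle.*

*Proof.* Axiom (i) is the identity $\mu(x)x=x$. Both $(x_+y^*_+)(x_-y^*_-)^{-1}$ and $(y_+x^*_+)(y_-x^*_-)^{-1}$ equal $\mu(x)\mu(y)$. Unique factorization gives the first and third of the identities

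$$x_+y^*_+=y_+x^*_+,\qquad x_-y^*_+=y_+x^*_-,\qquad x_-y^*_-=y_-x^*_-.\tag{3.1}$$

Multiplying the first on the left by $\mu(x)^{-1}=y_+\mu(x^*)^{-1}y_+^{-1}$ gives the second. These identities give (iii).

For (ii), given $x^*,y^*$, define $a\in G_+$ and $b\in G_-$ by $a^{-1}b=x^*_-(y^*_+)^{-1}$. By (3.1), the only possible preimage is $x=ax^*$, $y=by^*$. It is a preimage: we have $\mu(y)=ax^*_-(by^*_-)^{-1}$ and $\mu(x)=ax^*_+(y^*_+)^{-1}b^{-1}$, so $y_+=a$ and $x_-=b$. ∎

Call $\rho:\pi\to G$ *admissible* if $\rho(A)\subset G_+$ and $\rho(B)\subset G_-$. A *$G$-colouring* of a link is an admissible homomorphism for each part.

**Lemma 3.2.** *Colourings of $L$ by a crossed set $X$ correspond naturally to $G$-colourings $\rho$ together with points $x_i\in X$ satisfying $\mu(x_i)=\rho(m_i)$ and $\rho(l_i)x_i=x_i$.*

*Proof.* We may assume that $\Sigma$ is connected. Consider the fundamental groupoid of $(\Sigma\times I)\setminus L$, taking as objects the vertical arcs over points $p$ outside the diagram.

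An admissible $\rho$ extends uniquely to a functor sending top paths into $G_+$ and bottom paths into $G_-$. To see this, choose a top path $\alpha_p$ and a bottom path $\beta_p$ from the base point to $p$. If $\rho(\alpha_p\beta_p^{-1})=g$, they must be sent to $g_+$ and $g_-$, and this choice works. A path missing the diagram is sent into $G_+\cap G_-=1$.

By van Kampen's theorem, such a functor is given by a pair in $G_+\times G_-$ for each edge. The pair records the values on the paths that cross the edge from left to right, above and below the strand. There are three relations at each crossing. They say that a path from west to east may pass on either side of the crossing, whether it runs above, between or below the strands. These are exactly the relations (3.1).

Label each edge by its meridian $g=g_+g_-^{-1}$. Then (3.1) is equivalent to the colouring rule for the crossed set $G$ with the conjugation action. This proves the correspondence for $X=G$.

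A colouring by general $X$ lies over a colouring by $G$. The rule transports the colour along the left-hand parallel of each strand. So the colouring is determined by one colour $x_i$ on each component, which must be fixed by the holonomy of that parallel. The framing is irrelevant because $\mu(x_i)$ fixes $x_i$. ∎

Now let $G$ and $X$ be finite. The space $\mathbb CX$ is a $G$-module graded by $\mu$. Let $V=\bigoplus_aV_a$ be a direct summand of it as a graded module. For commuting $a,b\in G$ put

$$t_V(a,b)=\operatorname{tr}(b^{-1}\mid V_a).$$

**Lemma 3.3.** *There is an R-matrix $R$ with*

$$f_R(L)=\sum_{\text{orientations of }L}\ \sum_\rho\ \prod_it_V(\rho(m_i),\rho(l_i)),\tag{3.2}$$

*where $\rho$ ranges over the $G$-colourings. For $V=\mathbb CX$, the inner sum is the number of $X$-colourings.*

*Proof.* The colouring rule defines, for each crossing sign, an operator on $\mathbb CX\otimes\mathbb CX$. These operators satisfy all oriented Reidemeister identities. On homogeneous components they act on each factor by an element of $G$. So they commute with the projection onto $V$ on either strand, and restrict to operators on $V\otimes V$ satisfying the same identities. By Lemma 3.2, contracting them over an oriented diagram gives the inner sum of (3.2).

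Give $V\oplus V^*$ its natural nondegenerate symmetric form. Let $R\in(V\oplus V^*)^{\otimes4}$ be the sum of the crossing tensors over the four orientations of an unoriented crossing. It is invariant under the half-turn, and contracting it sums over orientations. Each unoriented Reidemeister identity is therefore a direct sum of oriented ones. In an orthonormal basis, $R$ is an R-matrix. ∎

Let $L,L'$ be oriented, each with $c$ ordered components. A $G$-colouring $\rho'$ of $L'$ *matches* a $G$-colouring $\rho$ of $L$ if for each $i$ there are $g_i\in G$, $u_i\in\hat{\mathbb Z}^\times$ and $k_i\in\hat{\mathbb Z}$ with

$$\rho'(m'_i)=g_i\rho(m_i)g_i^{-1},\qquad\rho'(l'_i)=g_i\,\rho(l_i)^{u_i}\rho(m_i)^{k_i}\,g_i^{-1}.\tag{3.3}$$

The match is *strict* if all $u_i=1$. We say that $L'$ *(strictly) dominates* $L$ if every colouring of $L$ by a finite factorized group has a (strict) match.

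**Lemma 3.4.** *Fix an orientation and ordering of $L$.*

*(a) If $f_R(L)=f_R(L')$ for all $R$, then some orientation and ordering of $L'$ strictly dominates $L$.*

*(b) If the oriented links $L,L'$ have the same finite biquandle colouring numbers, then some ordering of $L'$ dominates $L$.*

*Proof.* Taking $G=1$ shows that the numbers of components agree.

Apply (3.2) to $V=\bigoplus_{j=1}^cV_j^{\oplus n_j}$ and extract the coefficient of $n_1\cdots n_c$. In case (a), the quantity

$$\sum_{\text{orientations}}\ \sum_{\sigma\in S_c}\ \sum_\rho\ \prod_it_{\sigma(i)}(\rho(m_i),\rho(l_i))\tag{3.4}$$

is thus the same for $L$ and $L'$ when $t_j=t_{V_j}$. By multilinearity this remains true when each $t_j$ is a linear combination of functions $t_V$. In case (b) the same holds without the sum over orientations, for linear combinations of the functions $t_{\mathbb CX}$.

Let $m,l\in G$ commute, and put $H=\langle m,l\rangle$. For $\langle m\rangle\le H_1\le H$, the set $G/H_1$ is crossed, with $\mu(gH_1)=gmg^{-1}$. For each character $\chi$ of $H/\langle m\rangle$, the module $V=\operatorname{Ind}_H^G\chi$ is a summand of $\mathbb C[G/\langle m\rangle]$, and

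$$t_V(a,b)=|H|^{-1}\sum_{g:\ g^{-1}ag=m,\ g^{-1}bg\in H}\chi(g^{-1}bg)^{-1}.$$

By Fourier inversion, in case (a) we may use the function

$$t(a,b)=\#\{g: g^{-1}ag=m,\ g^{-1}bg\in l\langle m\rangle\}.$$

In case (b), $|H_1|\,t_{\mathbb C[G/H_1]}(a,b)$ counts the $g$ with $g^{-1}ag=m$ and $g^{-1}bg\in H_1$. By Möbius inversion over $H_1$, we may use

$$t(a,b)=\#\{g: g^{-1}ag=m,\ \langle m,g^{-1}bg\rangle=H\}.$$

Given a colouring $\rho$ of $L$, let $t_j$ be this function for $(m,l)=(\rho(m_j),\rho(l_j))$. Then (3.4) is positive for $L$, hence for $L'$. So $\rho$ has a match for some choice of ordering and, in case (a), orientation.

There are finitely many such choices. If each failed for some colouring, then all would fail for the product of those colourings, which is impossible. ∎

## 4. Covers that are uniform over the top

In §§4–5 we fix one part of a reduced representative. All statements also hold with top and bottom interchanged.

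We use the following case of [Sh, Theorem 1.6]. It applies to closed hyperbolic 3-manifold groups because they are virtually compact special [Ag].

**Shepherd's theorem.** *Let $H$ be a hyperbolic, virtually compact special group. Let $A,B$ be quasiconvex subgroups with $A\cap gBg^{-1}=1$ for all $g\in H$. Then there are a finite-index normal subgroup $\dot H$ and a homomorphism $r:\dot H\to B$ that is the identity on $B\cap\dot H$ and is trivial on every $\dot H\cap gAg^{-1}$.*

**Lemma 4.1.** *There is a finite-index subgroup $A^*\le A$ with the following property. For every finite-index $B_0\le B$, some finite-index normal subgroup $K$ of $\pi$ satisfies $A^*\subset K$ and $K\cap B\subset B_0$.*

*Proof.* Genus zero is trivial. In genus one, $M$ is toral. By (2.1), top and bottom do not lie on the same Seifert piece, so (L2) applies. Assume from now on that the genus is at least two.

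*Step 1: cutting along tori.* Cut $M$ along a maximal family of disjoint, pairwise non-parallel, non-peripheral incompressible tori. Each torus separates $\Sigma\times I$. It does not separate top from bottom, since it has degree zero over $\Sigma$. Hence $M=M_0\cup\bigcup_jW_j$, where $M_0$ contains top and bottom, every incompressible torus in $M_0$ is peripheral, and each $W_j$ is toral and attached along one torus.

Let $Z$ be a compact hyperbolic manifold with connected totally geodesic boundary homeomorphic to $\Sigma$. Attach copies of $Z$ to the top and bottom of $M_0$. Since $Z$ is acylindrical, the result $Y$ is irreducible, atoroidal and not Seifert fibred. So $Y$ is hyperbolic of finite volume.

*Step 2: filling.* Let $N_0$ be the double of $M_0$ along top and bottom. Choose slopes $s$ on the boundary tori of $M_0$ so that:

* the closed manifold $Y(s)$ is hyperbolic;
* in the double $N_0(s)$ of $M_0(s)$, each filled JSJ piece of $N_0$ is still hyperbolic, or still Seifert fibred with hyperbolic base.

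By Thurston's Dehn filling theorem, it suffices to avoid finitely many slopes on each torus and to have large intersection numbers with the fibres.

Then $N_0(s)$ is irreducible. So top and bottom are incompressible in $M_0(s)$, since a compressing disc would double to an essential sphere.

Every $\mathbb Z^2$ in $\pi_1N_0(s)$ is conjugate into a filled Seifert piece or a JSJ torus. By Lemma 2.2 for $M_0$, the map $\varepsilon$ vanishes on all of these. By Lemma 2.2 again, (2.1) holds in $\pi_1M_0(s)$.

It also holds in

$$H=\pi_1Y(s)=\pi_1Z*_A\pi_1M_0(s)*_B\pi_1Z.$$

Indeed, a path from a top edge to a bottom edge in the Bass–Serre tree contains a top edge and a bottom edge that meet at an $M_0(s)$-vertex.

The surface groups $A,B\le H$ are not virtual fibres, since each has infinite index in a copy of $\pi_1Z$, which has infinite index in $H$. So they are quasiconvex.

Apply Shepherd's theorem. The normal core of $r^{-1}(B_0)$ in $H$ contains $A\cap\dot H$ and meets $B$ inside $B_0$. Pulling back proves the lemma for $\pi_1M_0$.

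*Step 3: extending over the $W_j$.* Let $n$ be a common multiple of the constants of Lemma 2.3 for the $W_j$. By the cusp covering property of $Y$, there is a finite quotient of $\pi_1M_0$ whose kernel on each boundary torus $T$ lies in $n\pi_1T$. Fix one, and take its product with each quotient from Step 2. This shrinks $A^*$ by a finite index that is independent of $B_0$.

By (L1), each $\pi_1W_j$ has a finite quotient with the same kernel on the attaching torus. These quotients form a tree of finite groups. A finite quotient of its fundamental group that is injective on the vertex groups gives $K$. ∎

**Proposition 4.2.** *For every finite-index $A_1\le A$ there is a finite $\pi$-set $\Omega_0$ such that $B$ fixes a point, and all points have the same stabilizer $A_0$ in $A$, with $A_0\subset A_1$.*

*Proof.* Let $\mathcal K$ be the set of finite-index normal subgroups of $\pi$ containing $A^*$. In $\varprojlim_{K\in\mathcal K}\pi/K$, the image of $A$ is finite, and the torsion-free group $\hat B$ embeds by Lemma 4.1. So no nontrivial element of the image of $A$ is conjugate into $\hat B$.

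By compactness there is $K_0\in\mathcal K$ with the following property: if $a\in A$ is conjugate modulo $K_0$ to an element of $B$, then $a$ lies in every member of $\mathcal K$.

Since $A$ is a retract, there is a finite-index normal subgroup $K_1$ of $\pi$ with $K_1\subset K_0$ and $K_1\cap A\subset A_1$. Choose $K\in\mathcal K$ with $K\cap B\subset K_1$, and put $\Omega_0=\pi/B(K\cap K_1)$.

Suppose $a\in A$ fixes a point. Then $a$ is conjugate modulo $K\cap K_1$ to some $b\in B$. Thus $a\in K$, so $b\in K\cap B\subset K\cap K_1$, and so $a\in K\cap K_1$. Hence all stabilizers equal $A\cap K\cap K_1$. ∎

## 5. Completing a finite quotient to a factorized group

**Lemma 5.1.** *Let $\rho:\pi\to G$ be admissible, with $G$ finite. Let $E\to G$ and $E_+\to G_+$ be surjections of finite groups, with given lifts $\pi\to E$ of $\rho$ and $A\to E_+$ of $\rho|_A$.*

*Then there are a finite factorized group $G^*$, an admissible $\rho^*:\pi\to G^*$, and homomorphisms $G^*\to E$ and $G^*_+\to E_+$ carrying $\rho^*$ to the given lifts. The composite $G^*\to G$ sends $G^*_\pm$ into $G_\pm$, and on $G^*_+$ it agrees with $G^*_+\to E_+\to G_+$.*

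*Proof.* The fibre product $C=E\times_GE_+$ surjects onto $G_+$ and receives a homomorphism from $A$. Choose $\Omega_0$ by Proposition 4.2 with $A_0\subset\ker(A\to C)$, and let $\omega_0$ be a point fixed by $B$. Put

$$\Gamma=C\times A/A_0\times\mathbb Z/|\Omega_0|,$$

and embed $A/A_0$ diagonally in the first two factors.

The group $\Gamma$ acts transitively on $G/G_-$ through $G_+$. The fibres of the orbit map $\Gamma\to G/G_-$ have size $d|\Omega_0|$ for some integer $d$. Let

$$\Omega=\Omega_0\times G/G_-\times\{1,\dots,d\},$$

with $\pi$ acting on the first two factors.

Both $\Gamma$ and $\Omega$ are free $A/A_0$-sets over $G/G_-$, with fibres of the same size. They are therefore isomorphic over $G/G_-$. Indeed, over one point of each $A$-orbit, the two fibres are free sets of equal size for the stabilizer of that point in $A/A_0$.

Transport the left regular action of $\Gamma$ to $\Omega$ by such an isomorphism. Define

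$$G^*=\{(\sigma,e)\in\operatorname{Sym}(\Omega)\times E:\ \sigma\text{ covers the action of }e\text{ on }G/G_-\}.$$

Let $G^*_+$ be $\Gamma$, embedded by its action and its projection to $E$. Let $G^*_-$ be the stabilizer of $(\omega_0,G_-,1)$. Since $\Gamma$ acts simply transitively, $G^*$ is factorized.

The action of $\pi$ and its lift to $E$ define $\rho^*$. By construction it sends $A$ into $G_+^*$ and $B$ into $G^*_-$. The projections $G^*\to E$ and $\Gamma\to E_+$ have the stated properties. ∎

**Proposition 5.2.** *Let $Q$ be a finite quotient of $\pi$. The quotient map factors as $\pi\xrightarrow{\rho}G\to Q$, with $G$ finite and factorized and $\rho$ admissible, so that the following holds. For every $U\le Q$, the image of $H_2(G_+;\mathbb F_2[Q/U])$ in $H_2(Q;\mathbb F_2[Q/U])$ is contained in the image of $H_2(A;\mathbb F_2[Q/U])$. The same holds for $G_-$ and $B$.*

*Proof.* Lemma 5.1 with $G=1$ and $E=Q$ gives a factorization $\pi\to G\to Q$. Put $\mathsf F=\bigoplus_U\mathbb F_2[Q/U]$.

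Let $E_+\to G_+$ be the fibre product of the finitely many extensions classified by the kernel of

$$H^2(G_+;\mathsf F^*)\to H^2(A;\mathsf F^*).$$

Then $\rho|_A$ lifts to $E_+$, and this kernel dies in $H^2(E_+;\mathsf F^*)$. Dually, the image of $H_2(E_+;\mathsf F)$ in $H_2(G_+;\mathsf F)$ lies in that of $H_2(A;\mathsf F)$.

Lemma 5.1 with $E=G$ now gives the assertion for the top. Repeat the argument for the bottom. This preserves the assertion for the top, because the new $G_+$ maps into the old one. ∎

## 6. From colourings to a profinite isomorphism

**Proposition 6.1.** *Suppose that $L'$ dominates $L$, and that $L$ dominates $L'$ after some change of orientations and ordering. Then the parts of $L$ and $L'$ have the same sets of component indices. For corresponding parts there is an isomorphism $\psi:\hat\pi'\to\hat\pi$ that carries $\bar A'$ and $\bar B'$ onto conjugates of $\bar A$ and $\bar B$, and satisfies*

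$$\psi(m'_i)=g_im_ig_i^{-1},\qquad\psi(l'_i)=g_il_i^{u_i}g_i^{-1}\tag{6.1}$$

*with $g_i\in\hat\pi$ and $u_i\in\hat{\mathbb Z}^\times$. If $L'$ strictly dominates $L$, we can take all $u_i=1$.*

*Proof.* Homology has coefficients in $\mathbb F_2$ unless indicated otherwise. For an open subgroup $U\le\hat\pi$, let $M_U$ be the corresponding cover.

The manifold $M$ is aspherical, and $\pi$ is good in Serre's sense [AFW]. (In positive genus it is a retract of the good group $\pi_1N$.) So

$$H_2(\hat\pi;\mathbb F_2[\hat\pi/U])=H_2(U)=H_2(M_U).$$

The only nontrivial relation among the classes of the boundary components of $M_U$ is that their sum is zero. The image of $H_2(A;\mathbb F_2[\hat\pi/U])$ is the span $\mathcal T_U$ of the components over the top. These components are linearly independent, since $M_U$ also has boundary tori over the link.

*Step 1: a homomorphism.* Take a part of $L$ and a part of $L'$ that share an index, say $1$. For a finite quotient $Q$ of $\pi$, colour the chosen part of $L$ as in Proposition 5.2, and colour the other parts trivially. Restrict a matching colouring to $\pi'$ and compose with $G\to Q$. The resulting map $\pi'\to Q$ has three properties.

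* It satisfies (3.3) for the indices common to the two parts.
* It kills $m'_j$ and $l'_j$ for the other indices of the part of $L'$.
* For every $U\le Q$, it sends $H_2(A';\mathbb F_2[Q/U])$ into the image of $H_2(A;\mathbb F_2[Q/U])$, and likewise for $B',B$.

The maps with these properties form an inverse system of nonempty finite sets as $Q$ varies. A point of the limit gives $\psi:\hat\pi'\to\hat\pi$. By compactness it has the first two properties, with $g_i\in\hat\pi$. Since continuous homology commutes with inverse limits, we also get

$$\psi_*H_2(A';\mathbb F_2[\hat\pi/U])\subset\mathcal T_U\quad\text{for all open }U\le\hat\pi,\tag{6.2}$$

and likewise for the bottom.

*Step 2: $\psi$ is onto.* Suppose its image lies in an open subgroup $U$. The sum of the boundary classes of $M'$ is zero, so it maps to a relation in $H_2(M_U)$.

By (6.2), top and bottom contribute only components over top and bottom. For a common index $i$, the torus $T'_i$ contributes a single torus that covers $T_i$ with degree one. The other tori contribute zero.

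The relation is nontrivial because of the index $1$, so it involves every boundary component of $M_U$. Hence the whole preimage of $T_1$ is one torus of degree one, and $U=\hat\pi$.

The same relation shows that every index of the part of $L$ occurs in the part of $L'$. It also shows that $A'\neq1$ if $A\ne1$.

*Step 3: $\psi$ is an isomorphism.* By Step 2, the partition of the indices given by $L$ refines that given by $L'$. By symmetry the numbers of parts are equal, so the partitions agree.

We now have epimorphisms in both directions between the products, over all parts, of the groups $\hat\pi'$ and of the groups $\hat\pi$. Finitely generated profinite groups are Hopfian, so each $\psi$ is an isomorphism.

*Step 4: top and bottom.* Suppose $A'\ne1$, and put $S=\psi(\bar A')$, a profinite surface group.

Let $S_0$ be open and normal in $S$. Choose a descending chain of open normal subgroups $K_n$ of $\hat\pi$ with trivial intersection, and put $U_n=S_0K_n$. Then

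$$\mathbb F_2=H_2(S_0)=\varprojlim H_2(U_n).$$

By (6.2), the nonzero element $(z_n)$ of this group has $z_n\in\mathcal T_{U_n}$. In particular $A\ne1$.

The orbits of $S_0$ on $\hat\pi/\bar A$ correspond to compatible sequences of top components of the covers $M_{U_n}$. Call such a sequence *odd* if all but finitely many of its successive covering degrees are odd.

An odd sequence exists, because each component occurring in $z_n$ is covered with odd degree by one occurring in $z_{n+1}$. Different odd sequences define different nonzero elements of $H_2(S_0)$. So there is exactly one odd sequence.

The group $S$ normalizes every $U_n$ and acts on the covers by deck transformations, so it preserves this sequence. Thus the closed set

$$\{x\in\hat\pi/\bar A:\ Sx=S_0x\}$$

is nonempty. These sets decrease with $S_0$, so they have a common point, and that point is fixed by $S$. Therefore $S\subset g\bar Ag^{-1}$ for some $g$.

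For $U$ open and normal, $\psi_*$ embeds $\mathcal T'_{\psi^{-1}U}$ in $\mathcal T_U$. Comparing dimensions gives $[\hat\pi:US]\le[\hat\pi:U\bar A]$. So $US=Ug\bar Ag^{-1}$ for all such $U$, and $S=g\bar Ag^{-1}$. The bottom is treated in the same way.

*Step 5: framings.* The map $\hat w_i\psi$ kills $B'$ and agrees with $w'_i$ on the meridians, so it equals $\hat w'_i$. Evaluating on $l'_i$ gives $k_i=0$. ∎

## 7. Profinite isomorphisms of toral manifolds

The propagation of scale factors through Seifert pieces in this section follows ideas of Wilkes [W1] and Xu [X1].

Let $W',W$ be toral and let $\Psi:\widehat{\pi_1W'}\to\widehat{\pi_1W}$ be an isomorphism. Suppose we are given a bijection $T'\leftrightarrow T$ of boundary tori and elements $g_T$ with

$$\Psi(\overline{\pi_1T'})=g_T\,\overline{\pi_1T}\,g_T^{-1}.$$

We use two known results.

* The closures of the groups of the JSJ pieces and tori are their profinite completions. Their cosets form a profinite Bass–Serre tree, and $\Psi$ induces an equivariant isomorphism $\Phi$ of these trees. This is [WZ2, Theorem 4.3] for closed manifolds; see [W2] and [X1] for the bounded case.
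* In the profinite completion of a finite-volume hyperbolic 3-manifold group, the closures of the cusp groups form a malnormal family [WZ1].

By (L3), the closure of a boundary torus group fixes no edge of the tree, so it fixes exactly one vertex. Attach there a pendant edge, and do so equivariantly for each coset of this closure. Extend $\Phi$ by sending the identity coset for $T'$ to the coset of $g_T$.

We obtain a bijection of pieces and tori, together with isomorphisms

$$f_P:\widehat{\pi_1P'}\to\widehat{\pi_1P},\qquad f_T:\widehat{\pi_1T'}\to\widehat{\pi_1T},$$

compatible with the inclusions up to conjugacy. On a boundary torus, $f_T(x)=g_T^{-1}\Psi(x)g_T$. Seifert pieces correspond to Seifert pieces, since exactly their completions have nontrivial centre.

Call $f_T$ *integral* if it maps $\pi_1T'$ onto $\pi_1T$. The group $\hat{\mathbb Z}/\mathbb Z$ is torsion-free. So $f_T$ is integral as soon as it maps a finite-index subgroup of $\pi_1T'$ into $\pi_1T$. For the same reason, a unit of $\hat{\mathbb Z}$ that is a ratio of integers is $\pm1$.

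A slope $\alpha$ on $T$ is *preserved with scale* $s\in\hat{\mathbb Z}^\times/\pm1$ if $f_T(\alpha')=s\alpha$ for some slope $\alpha'$ on $T'$. Comparing intersection numbers gives:

$$\text{two different preserved slopes have scales with product }\pm\det f_T.\tag{7.1}$$

**Hyperbolic pieces.** Choose vertices $v',v$ of the ordinary Bass–Serre trees over $P',P$. By Xu's theorem we can choose $g$ with $\Phi(v')=gv$ such that $x\mapsto g^{-1}\Psi(x)g$ maps $\pi_1P'$ onto $\pi_1P$. By Mostow rigidity, this isomorphism is induced by a homeomorphism $F_P$, with a lift $\tilde F_P$ to the universal covers.

Let $e'$ be an ordinary edge at $v'$, possibly pendant. The edges $\Phi(e')$ and $g\tilde F_P(e')$ at $gv$ have the same stabilizer. By malnormality,

$$\Phi(e')=g\tilde F_P(e').\tag{7.2}$$

So $F_P$ induces $f_T$ on every boundary torus of $P$, and these maps are integral.

**Seifert pieces.** Write

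$$\pi_1P=\Big\langle a_i,b_i,x_j,c_k,h\ \Big|\ h\text{ central},\ x_j^{p_j}h^{q_j}=1,\ \prod[a_i,b_i]\prod x_j\prod c_k=h^e\Big\rangle,$$

with boundary groups $\langle c_k,h\rangle$. The group $O=\pi_1P/\langle h\rangle$ is the free product of the $\langle x_j\rangle$ and a free group. By the standard theory of free profinite products, $\hat O$ has trivial centre, and the $\langle x_j\rangle$ represent its conjugacy classes of nontrivial maximal finite subgroups.

Hence $f_P(h')=h^{\lambda_P}$ for a unit $\lambda_P$. After renumbering, $p'_j=p_j$, and in $\hat O$ the elements $x'_j,c'_k$ map to conjugates of powers $x_j^{r_j},c_k^{\nu_k}$.

In the abelianization of $\hat O$ we get $\sum r_jx_j+\sum\nu_kc_k=0$. The defining relations there are $p_jx_j=0$ and $\sum x_j+\sum c_k=0$. So there is a unit $\nu$ with

$$\nu_k=\nu\ \text{ for all }k,\qquad r_j\equiv\nu\pmod{p_j}.\tag{7.3}$$

In particular, $\det f_T=\pm\lambda_P\nu$ is the same, up to sign, on all boundary tori of $P$.

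**Proposition 7.1.** *Suppose $f_T$ is integral on every boundary torus of $W$.*

*(a) There is a homeomorphism $F:W'\to W$ inducing all the maps $f_T$.*

*(b) Suppose $\varepsilon',\varepsilon$ are epimorphisms from $\pi_1W',\pi_1W$ to $\mathbb Z$ that vanish on all $\mathbb Z^2$ subgroups, with $\hat\varepsilon\Psi=\hat\varepsilon'$. Then $F$ has an equivariant lift to the infinite cyclic covers which, for every boundary torus with $\hat\varepsilon(g_T)=0$, carries the base lift of $T'$ to the base lift of $T$.*

Here the base lift is the one corresponding to the identity coset.

*Proof.* (a) Suppose a Seifert piece $P$ has one integral torus. Then $\lambda_P=\pm1$, and $\det f_T=\pm1$ on all its tori. Each JSJ torus of $P$ either adjoins a hyperbolic piece or carries two different fibres. In the second case both fibres have scale $\pm1$, by (7.1). In either case the torus is integral. By connectedness, all $f_T$ are integral.

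For a Seifert piece, choose the orientations of fibre and base so that $\lambda_P=\nu=1$. Choose the boundary sections so that $c_k=f_T(c'_k)$.

By (7.3), $f_P(x'_j)$ is conjugate to $x_jh^{t_j}$ for some $t_j\in\hat{\mathbb Z}$. Taking $p_j$-th powers gives $p_jt_j=q_j-q'_j$, so $t_j\in\mathbb Z$. Replace $x_j$ by $x_jh^{t_j}$, so that $q_j=q'_j$.

Since $h$ has infinite order in $H_1(P)$, abelianizing the long relation gives $e=e'$. The first Betti numbers show that the genera agree. So $P'$ and $P$ have the same Seifert invariants relative to these sections, and there is a homeomorphism $F_P$ with $h'\mapsto h$ and $c'_k\mapsto c_k$.

The maps $F_P$ induce the same isomorphism on each torus from both sides. After isotopies they glue to give $F$.

(b) Fix $n$ and consider the $n$-fold cyclic covers. The isomorphism $\Phi$ induces a $\mathbb Z/n$-equivariant bijection between their lifted pieces and tori, preserving incidence.

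We claim that each $F_P$ has an equivariant lift that induces this bijection on lifted tori. For a Seifert piece, every element has a power in a $\mathbb Z^2$, so $\varepsilon$ vanishes on the piece. The cover is then trivial over it, and we use the bijection of lifted pieces. For a hyperbolic piece, use $\tilde F_P$ followed by the deck transformation $\hat\varepsilon(g)\bmod n$; this works by (7.2).

Every lifted torus maps homeomorphically to its image, so these lifts glue. Thus $F$ has an equivariant lift to the $n$-fold covers that carries the base lift of $T'$ to the base lift of $T$ shifted by $\hat\varepsilon(g_T)$.

This holds for all $n$, so $\varepsilon F_*=\varepsilon'$. Normalize a lift of $F$ to the infinite cyclic covers at one torus with $\hat\varepsilon(g_T)=0$, if there is one. Its shift at any other such torus is divisible by every $n$, hence is zero. ∎

## 8. Proofs of Theorems A and B

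Consider corresponding parts and $\psi$ as in Proposition 6.1. Their genera agree, since $\hat A'\cong\hat A$.

First suppose the genus is zero and one of $\pi,\pi'$ is abelian. By residual finiteness both are. Then the parts are both unknots or both Hopf links. The two oriented Hopf links are reversed mirror images of each other. If $u_1=1$, then (6.1) shows that the linking numbers agree, so the Hopf links are equal. We exclude these cases from now on. Then $M$ and $M'$ are toral in genus zero and one.

In positive genus, conjugate $\psi$ so that $\psi(\bar A')=\bar A$, and write $\psi(\bar B')=\beta\bar B\beta^{-1}$. By (2.2), the maps $\psi$ and $\psi^\sharp$, together with $t'\mapsto\beta t(\beta^\sharp)^{-1}$, define a homomorphism

$$\Psi:\widehat{\pi_1N'}\to\widehat{\pi_1N}.$$

The same construction applied to $\psi^{-1}$ gives its inverse. It satisfies $\hat\varepsilon\Psi=\hat\varepsilon'$. It matches the boundary tori with conjugators $g_i$ and $g_i^\sharp$, which lie in $\ker\hat\varepsilon$.

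**Lemma 8.1.** *Every $u_i$ is $\pm1$.*

*Proof.* Apply §7 to $W=M$ in genus at most one, and to $W=N$ otherwise. We have $\det f_{T_i}=\pm u_i$. Determinants are constant up to sign across Seifert pieces, and equal $\pm1$ on hyperbolic pieces. So we are done if $W$ has a hyperbolic piece.

This is always so in genus at least two. Otherwise $\varepsilon$ would vanish on all pieces of $N$, by Lemma 2.2. Its dual surface, the top, would then be homologous to a combination of tori. But tori have degree zero over $\Sigma$.

Now let the genus be zero or one, let all pieces be Seifert fibred, and suppose $u:=u_1\ne\pm1$. All determinants are $\pm u$. Meridians are preserved with scale $\pm1$, and fibres are preserved. Propagating (7.1) from $T_1$ shows that every preserved slope has scale $\pm1$ or $\pm u$. Consequently:

$(*)$ *Of two different preserved slopes on a torus, one has scale $\pm1$ and the other has scale $\pm u$. In particular, no torus has three preserved slopes.*

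Each JSJ or link torus $T$ cuts the ambient manifold, $S^3$ or $T^2\times I$, into two *sides*. For a side $C$, the kernel of $H_1(T;\mathbb Q)\to H_1(C;\mathbb Q)$ has rank at most one. If it has rank one, denote its slope by $\alpha_C$. This happens whenever $\partial C=T$.

The slope $\alpha_C$ is preserved. Indeed, $H_1(C;\hat{\mathbb Z})$ is computed from a tree of pieces and tori by killing meridians, and the maps $f_P,f_T$ respect this description.

*No piece $P$ has only one boundary torus $T$.* Such a torus does not separate top from bottom, so it compresses in the ambient manifold. The compressing disc lies outside $P$, and filling $P$ along its slope gives $S^3$. That slope therefore differs from both $h_P$ and $\alpha_P$. These two also differ from each other, since $h_P$ has infinite order in $H_1(P)$. This contradicts $(*)$.

*If $\partial C=T$, then $\alpha_C$ has scale $\pm1$.* We use induction on the number of pieces in $C$. If there are none, $\alpha_C$ is a meridian. Otherwise let $P$ be the piece of $C$ adjoining $T$. It has at least one other boundary torus. By induction, the far sides of these other tori give slopes $\alpha_j$ of scale $\pm1$.

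* If $\lambda_P=\pm1$, then $\alpha_1=h_P$ by $(*)$. So $\alpha_C=h_P$, which has scale $\pm1$.
* If $\lambda_P=\pm u$, then no $\alpha_j$ is the fibre. Hence $h_P$ is nonzero in $H_1(P;\mathbb Q)/\langle\alpha_j\rangle$, which embeds in $H_1(C;\mathbb Q)$. So $\alpha_C\ne h_P$, and $\alpha_C$ has scale $\pm1$ by $(*)$.

In genus zero, take $C$ to be the exterior of the first component. Then $\alpha_C=l_1$ has scale $\pm u$, a contradiction.

In genus one, top and bottom lie on different pieces, by (2.1). By $(*)$, some piece $P$ on the path between them has $\lambda_P=\pm1$. It lies between two tori parallel to the top in $T^2\times I$, so $h_P\neq0$ in $H_1(T^2\times I;\mathbb Q)$.

Since $P$ is not a product, it has a third boundary torus. The far side $C$ of that torus contains neither top nor bottom. Then $\alpha_C$ has scale $\pm1$, so $\alpha_C=h_P$ by $(*)$. This contradicts $h_P\ne0$.

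So $u=\pm1$, and all $u_i$ are $\pm u$. ∎

**Proposition 8.2.** *Corresponding parts are equal or are reversed mirror images. If all $u_i=1$, they are equal.*

*Proof.* By Lemma 8.1 the boundary maps are integral, so Proposition 7.1 applies. In genus zero it gives a homeomorphism $M'\to M$ with $m'_i\mapsto m_i$ and $l'_i\mapsto l_i^{u_i}$. This extends over $S^3$.

In positive genus apply Proposition 7.1 to the doubles; the hypothesis of (b) holds by Lemma 2.2. Fill all boundary tori of the infinite cyclic covers along their meridians. We obtain an end-preserving homeomorphism $\Sigma'\times\mathbb R\to\Sigma\times\mathbb R$.

By (b), it carries the base copy of the part of $L'$ to the base copy of the part of $L$. By Waldhausen's results on products [Wa, §3], after an isotopy it restricts to $\varphi\times\mathrm{id}$ on $\Sigma'\times I$, for a homeomorphism $\varphi:\Sigma'\to\Sigma$.

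In either case, if the homeomorphism preserves orientation, then all $u_i=1$ and the parts are equal. If it reverses orientation, then all $u_i=-1$ and the parts are reversed mirror images. ∎

**Proof of Theorem A.** Suppose all partition functions agree on $L$ and $L'$. Apply Lemma 3.4(a) in both directions, then Proposition 6.1 with all $u_i=1$, and then Proposition 8.2. With suitable orientations, $L$ and $L'$ have the same parts. So they are equal. ∎

**Proof of Theorem B.** Taking the reversed mirror image preserves the left side of every strand, and hence all crossing relations. So (3) implies (2), and (2) clearly implies (1). Lemma 3.4(b) and Propositions 6.1 and 8.2 show that (1) implies (3).

If both links are classical, run the argument using only factorizations with $G_+=1$. Their crossed sets are quandles. In Step 1 of Proposition 6.1 take $G=G_-=Q$. The homological conditions in that step are vacuous because $A'=B'=1$. The rest of the proof is unchanged. ∎

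## 9. A direct proof for the fundamental biquandle

We reprove (2)⇒(3) for links with one part, without §§4–8. Factorized groups and crossed sets may now be infinite; Lemmas 3.1 and 3.2 still hold.

Suppose a triple $(G;A,B)$ satisfies (2.1), and let $g\notin AB$. Put

$$G_1=G*\langle t\rangle,\qquad A_1=\langle A,gt\rangle,\qquad B_1=\langle B,t\rangle.$$

Then $g\in A_1B_1$. Every admissible homomorphism $\rho$ from $G$ to a factorized group extends uniquely to an admissible one on $G_1$, by $t\mapsto\rho(g)_-$.

The new triple also satisfies (2.1), by Stallings' fibre product argument. Let $K$ be a $K(G,1)$. Over $K\vee S^1$, represent $A_1\cong A*\mathbb Z$ by the cover $K_A$ with a $t$-edge from the vertex $Ag$ to the vertex $A$. Represent $B_1\cong B*\mathbb Z$ by $K_B$ with a $t$-loop at $B$.

The components of $K_A\times_KK_B$ are simply connected and are indexed by double cosets. The single new edge of the fibre product joins the different components $AgB$ and $AB$. So all components remain simply connected, which is (2.1).

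Start from $(\pi;A,B)$ and repeat this countably often, treating every element eventually. The limit is a factorized group

$$G_\infty=\pi*F,\qquad (G_\infty)_+=A*F_+,\qquad(G_\infty)_-=B*F_-,$$

where $F$ and $F_\pm$ are free. Equip it with the crossed set $\coprod_iG_\infty/\langle m_i,l_i\rangle$, where $\mu$ sends the $i$-th base coset to $m_i$.

By Lemma 3.2, morphisms from this pair to any pair $(G,X)$ correspond naturally to $X$-colourings of $L$. By Yoneda's lemma, isomorphic fundamental biquandles therefore give isomorphic pairs.

Unless $L$ is the unknot, $M$ has incompressible boundary, so $\pi$ is freely indecomposable and not cyclic. Thus $G_\infty$ is free exactly for the unknot. In all other cases, Kurosh's theorem shows that an isomorphism of pairs carries $\pi'$, $A'$ and $B'$ onto conjugates of $\pi$, $A$ and $B$. The crossed sets show that it also matches the groups $\langle m_i,l_i\rangle$, with their meridians, up to conjugacy.

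Free factors are malnormal. So we obtain an isomorphism $\pi'\to\pi$ that respects top, bottom, boundary tori and meridians up to conjugacy in $\pi$. By Waldhausen's theorem [Wa, Theorem 6.1], it is induced by a homeomorphism of the exteriors. This extends over $S^3$ or $\Sigma\times I$, and (3) follows as in Proposition 8.2. ∎

## References

[Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AFW] M. Aschenbrenner, S. Friedl, H. Wilton, *3-Manifold Groups*, EMS, 2015.

[BN] J. Behrstock, W. Neumann, *Quasi-isometric classification of non-geometric 3-manifold groups*, arXiv:1001.0212.

[C] *Cubical residual complexes and profinite rigidity of real hyperbolic lattices*, arXiv:2609.16020.

[CESY] W. E. Clark, M. Elhamdadi, M. Saito, T. Yeatman, *Quandle colorings of knots and applications*, J. Knot Theory Ramifications 23 (2014).

[Da] J. Darné, *Profinite rigidity and quandle colourings*, arXiv:2610.06485.

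[Ei] E. Einstein, *Hierarchies for relatively hyperbolic virtually special groups*, arXiv:1903.12284.

[FJK] R. Fenn, M. Jordan-Santana, L. Kauffman, *Biquandles and virtual links*, Topology Appl. 145 (2004).

[FKM] R. Fenn, L. Kauffman, V. Manturov, *Virtual knot theory – unsolved problems*, arXiv:math/0405428.

[Ku] G. Kuperberg, *What is a virtual link?*, Algebr. Geom. Topol. 3 (2003).

[LYZ] J.-H. Lu, M. Yan, Y.-C. Zhu, *On the set-theoretical Yang–Baxter equation*, Duke Math. J. 104 (2000).

[M] *Recognizing oriented knots from finite quotients with one marked element*, arXiv:2610.13260.

[NOSY] S. Nelson, K. Oshiro, A. Shimizu, Y. Yaguchi, *Biquandle virtual brackets*, arXiv:1701.03982.

[RSS] G. Regts, A. Schrijver, B. Sevenster, *On the existence of real R-matrices for virtual link invariants*, arXiv:1503.01882.

[Sc] A. Schrijver, *On virtual link invariants*, arXiv:1211.3572.

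[Sh] S. Shepherd, *Imitator homomorphisms for special cube complexes*, Trans. Amer. Math. Soc. 376 (2023); arXiv:2107.10925.

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).

[W1] G. Wilkes, *Profinite rigidity of graph manifolds and JSJ decompositions of 3-manifolds*, arXiv:1605.08244.

[W2] G. Wilkes, *Profinite completions, cohomology and JSJ decompositions of compact 3-manifolds*, arXiv:1802.09282.

[WZ1] H. Wilton, P. Zalesskii, *Distinguishing geometries using finite quotients*, Geom. Topol. 21 (2017).

[WZ2] H. Wilton, P. Zalesskii, *Profinite detection of 3-manifold decompositions*, Compos. Math. 155 (2019).

[Ws] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Studies 209, 2021.

[X1] X. Xu, *Profinite almost rigidity in 3-manifolds*, arXiv:2410.16002.

[X2] X. Xu, *Profinite rigidity in lattices of* $\mathrm{PSL}(2,\mathbb C)$, arXiv:2608.07350.
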